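\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\PW}{\mathbb P^{\mathrm{WP}}_g}
\newcommand{\EW}{\mathbb E^{\mathrm{WP}}_g}
\newcommand{\D}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\pp}{\mathsf p}
\newcommand{\ff}{\mathsf f}
\newcommand{\VV}{\mathsf V}
\newcommand{\ww}{\mathsf w}
\newcommand{\one}{\mathbf 1}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{corr}[lem]{Corollary}
\newtheorem{conj}[lem]{Conjecture}

\title{\bf Liouville quantum gravity in high genus is contiguous to the Weil--Petersson model}
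\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\paragraph{Abstract.}
Polyakov's measure of pure two-dimensional quantum gravity is the continuum counterpart of uniform random maps of genus $g$. We prove that, as $g\to+\infty$, the law it induces on moduli space and the Weil--Petersson law are mutually contiguous. The density is bounded in every $L^p$, and is asymptotically a product over closed geodesics. Hence every property that holds with high probability for Weil--Petersson surfaces also holds for uniformized quantum surfaces, and in particular these have the optimal spectral gap $\frac14$. We also obtain a Poisson limit for their length spectrum and a local limit for the Liouville field. The key step is to show that negative curvature gives the Liouville field a mass, uniformly in the surface.

\section{Introduction}

\paragraph{High genus maps and hyperbolic surfaces.}
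Budzinski and Louf proved that uniform triangulations \cite{BL19} and bipartite maps with prescribed face degrees \cite{BL20} have hyperbolic local limits when the genus is proportional to the size. High genus triangulations are now also known to have logarithmic diameter and typical distances \cite{BCL,Li}. A second theory of random surfaces of large genus was started by Mirzakhani \cite{Mi13}. It deals with hyperbolic surfaces sampled from the Weil--Petersson probability measure $\PW$ on the moduli space $\mathcal M_g$. Their length spectrum is asymptotically Poisson \cite{MP}, and their spectral gap tends to $\frac14$ \cite{AM,HMT}.

A central question is whether the two theories describe the same surfaces. So far they have mostly been compared one observable at a time. The limit length spectrum of \cite{MP} reappears for unicellular maps \cite{JL} and for metric maps \cite{BGL}, and triangulations with unconstrained genus give surfaces with nearly optimal spectral gap \cite{SW}. The closest comparison of the measures themselves that we know of is due to Vasudevan \cite{Va}. It bounds the distribution of triangulated surfaces in $\mathcal M_g$ up to factors exponential in $g$.

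\paragraph{Liouville quantum gravity in genus $g$.}
We answer this question for the continuum model of random maps, which was proposed by Polyakov \cite{Po} and constructed by Guillarmou, Rhodes and Vargas \cite{GRV}. The introduction of \cite{BL20} points to the large genus behaviour of such continuum models as a gap in the theory.

Let $X$ be a closed oriented hyperbolic surface of genus $g$, with area $|X|=4\pi(g-1)$. Let $\cP(X)$ be the set of its unoriented primitive closed geodesics, and $\ell_\alpha$ the length of $\alpha\in\cP(X)$. For $s>1$, write
\[
\zeta_X(s)=\prod_{\alpha\in\cP(X)}\prod_{k\ge0}\big(1-e^{-(s+k)\ell_\alpha}\big)^2,
\qquad
S_s(X)=\sum_{\alpha\in\cP(X)}e^{-s\ell_\alpha}.
\]
The Selberg zeta function $\zeta_X$ extends analytically, with a simple zero at $1$. Fix $\gamma\in(0,2)$ and $\mu>0$, and let $Q=\frac2\gamma+\frac\gamma2$. Let $h$ be the Gaussian free field on $X$ with average zero and covariance $2\pi(-\Delta)^{-1}$. Its Gaussian multiplicative chaos is $M_h=\lim_{r\to0}r^{\gamma^2/2}e^{\gamma h_r(x)}dx$, where $h_r$ denotes circle averages. The \emph{Liouville partition function} is
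\begin{equation}\label{eq:Z}
Z(X)=\Big(\frac{\zeta_X'(1)}{|X|}\Big)^{-1/2}\int_\R\E\Big[\exp\Big(\frac{Q|X|}{2\pi}c-\mu e^{\gamma c}M_h(X)\Big)\Big]\frac{dc}{2\pi}.
\end{equation}
The \emph{Liouville field} is $c+h$ under the corresponding probability measure. \emph{Polyakov's measure} is the probability measure on $\mathcal M_g$ given by
\begin{equation}\label{eq:Pol}
\P_g(dX)=\frac1{\mathcal Z_g}\,\zeta_X(2)\,Z(X)\,\mathrm{Vol}_{\mathrm{WP}}(dX).
\end{equation}
Up to factors $e^{\mathrm{const}\cdot|X|}$, the numbers $\zeta_X'(1)$ and $\zeta_X(2)$ are the determinant of the Laplacian and the ghost determinant \cite{DP}. So for $\gamma=\sqrt{8/3}$, the measure $\P_g$ is the law of the modulus in pure gravity, as defined in \cite{GRV}. It is conjectured there to be the limit law of the conformal structure of large uniform maps of genus $g$. That identification is our motivation, but it is neither used nor proved here. Our results hold for \eqref{eq:Pol} with any $\gamma\in(0,2)$.

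\paragraph{Contiguity in high genus.}
Our main result is the following.

\begin{thm}\label{thm:main}
Let $R_g$ be the density of $\P_g$ with respect to $\PW$.
\begin{enumerate}
\item For every $p\ge1$, we have $\sup_g\EW[R_g^p]<+\infty$.
\item There are a constant $a>0$ and a measurable function $\rho:(0,+\infty)\to(0,+\infty)$, with $\rho(\ell)=1+O(e^{-s\ell})$ at infinity for some $s>1$, such that
\[
R_g(X)\prod_{\alpha\in\cP(X)}\rho(\ell_\alpha)^{-1}\xrightarrow[g\to+\infty]{}\frac1a\qquad\text{in $\PW$-probability.}
\]
\end{enumerate}
In particular, for any measurable sets $A_g\subset\mathcal M_g$, we have $\P_g(A_g)\to0$ if and only if $\PW(A_g)\to0$.
\end{thm}

Three remarks help to read this statement.
\begin{itemize}
\item The first item is quantitative. It gives $\P_g(A)\le C_\eta\,\PW(A)^{1-\eta}$ for all $\eta\in(0,1)$, all $g$ and all $A$.
\item The second item says that short closed geodesics carry all the difference between the two models. Contiguous models of random regular graphs are related in the same way through their short cycles \cite{Ja}.
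\item We will see that $\rho$ is not almost everywhere equal to $1$. So contiguity cannot be improved to convergence in total variation.
\end{itemize}

Every theorem on typical Weil--Petersson surfaces therefore applies to quantum gravity. We record two consequences.

\begin{corr}\label{cor:geom}
Let $X$ have law $\P_g$, and let $g\to+\infty$.
\begin{enumerate}
\item There is $c>0$ such that, with probability tending to $1$, the first nonzero eigenvalue of the hyperbolic Laplacian satisfies $\lambda_1(X)\ge\frac14-g^{-c}$.
\item The lengths $(\ell_\alpha)_{\alpha\in\cP(X)}$ converge in distribution to a Poisson point process with intensity $\rho(\ell)\frac{\cosh\ell-1}{\ell}d\ell$.
\end{enumerate}
\end{corr}

\paragraph{The local limit.}
We also obtain a continuum analogue of the main theorem of \cite{BL20}.

\begin{thm}\label{thm:local}
Sample $X$ from $\P_g$. Given $X$, sample the Liouville field and an independent uniform unit tangent vector, and use this vector to lift the field to the hyperbolic plane $\HH$. As $g\to+\infty$, the lifted field converges in law to a random distribution on $\HH$ whose law is invariant under isometries.
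\end{thm}

\paragraph{Asymptotic enumeration.}
As in \cite{BL19,BL20}, an enumerative estimate comes out of the probabilistic analysis.

\begin{corr}\label{cor:mass}
There are $A,C>0$ such that $\mathcal Z_g\sim CA^g(2g)!\,g^{-7/2}$ as $g\to+\infty$.
\end{corr}

Growth of order $(2g)!$ was predicted by Shenker \cite{Sh}. We do not compute the constants, nor the function $\rho$. The annulus amplitude proposed by A.~and Al.~Zamolodchikov \cite{ZZ} suggests the following formula.

\begin{conj}
We have $\rho(\ell)=\prod_{k\ge2}(1-e^{-k\ell})$. In other words, $R_g$ is asymptotically proportional to $\sqrt{\zeta_X(2)}$.
\end{conj}

\paragraph{Two results of independent interest.}
Theorem~\ref{thm:main} follows from a deterministic estimate on $Z(X)$ and a moment bound for the Weil--Petersson measure. We call $X=\Gamma\backslash\HH$ \emph{$L$-separated} if any two distinct axes of elements of $\Gamma$ with translation length at most $L$ are at distance more than $2L$.

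\begin{thm}\label{thm:det}
There are $f\in\R$ and a measurable $w:(0,+\infty)\to\R$ with the following properties.
\begin{enumerate}
\item For every $\delta>0$, there are $s>1$, $C>0$ and a function $\eta(L)$ tending to $0$ as $L\to+\infty$, such that $|w(\ell)|\le Ce^{-s\ell}$ for $\ell\ge\delta$, and every $L$-separated $X$ with systole at least $\delta$ satisfies
\[
\Big|\log Z(X)-f|X|-\sum_{\alpha\in\cP(X)}w(\ell_\alpha)\Big|\le\eta(L)\,S_s(X).
\]
\item There are $s>1$ and $C>0$ such that every closed hyperbolic surface $X$ satisfies
\[
\log Z(X)\le f|X|-\frac12\log\zeta_X(2)+C\,\frac{\zeta_X'(s)}{\zeta_X(s)}.
\]
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:WP}
For all $s>1$ and $K>0$, we have $\sup_g\EW\big[e^{KS_s}\big]<+\infty$.
\end{thm}

\paragraph{Sketch of the proof.}
The quantity $\log Z(X)$ is of order $g$, and we need it up to $o(1)$. We write it as the integral over $X$ of expectations of local observables, and we realize the field as the stationary solution of its Langevin equation. This equation was studied on a fixed surface in \cite{Ga,HKK,ORTW}, whereas we need bounds that are uniform in the surface. Once lifted to $\HH$, the equation depends on $X$ only through the periodicity of the noise. We remove this periodicity by Gaussian interpolation. The error is a mass of non-contractible Brownian loops killed by the exponential potential, in the spirit of the Helffer--Sj\"ostrand representation.

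Without killing, a geodesic of length $\ell$ would have weight about $e^{-\ell}$, which just fails to be summable. So any positive killing rate is enough. Proposition~\ref{prop:mass} provides such a rate along every deterministic path. Its proof uses a truncation of thick points as in \cite{Be}, followed by Gaussian isoperimetry. Half of the curvature term $Q$ is spent to absorb the perturbation of the noise, like sprinkling in percolation. In the thin parts of $X$, we weaken the potential and add a mass by hand.

For Theorem~\ref{thm:WP}, we group geodesics according to the subsurface that they fill, following Wu and Xue \cite{WX1,WX2}. We need a version of their counting estimate with constants exponential in the Euler characteristic, and we give a short direct proof of it.

\paragraph{Structure of the paper.}
Section~\ref{sec:prelim} collects known results. Section~\ref{sec:mass} introduces the Langevin equation and proves the killing estimate. Theorem~\ref{thm:det} is proved in Section~\ref{sec:covers}, Theorem~\ref{thm:WP} in Section~\ref{sec:WP}, and the remaining statements in Section~\ref{sec:end}. Two approximation lemmas on a fixed surface are left to the Appendix.

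\section*{Index of notations}
The letters $c,C$ denote positive constants that may change from line to line. Except in the Appendix, they never depend on the surface. For a random variable, $\|\cdot\|_p$ is the $L^p(\P)$ norm.
\begin{itemize}
\item $p_t$, $G_\kappa$: heat kernel and massive Green function of $\HH$.
\item $\lambda_A$, $\Lambda_A$, $\Psi_\kappa$: sums of $G_\kappa$ over deck transformations, see \eqref{eq:lambda} and \eqref{eq:Selberg}.
\item $\iota$, $\Omega$, $\chi$: thickness, thick part, and a cutoff supported in the thick part.
\item $F_X(m,b)$: free energy with mass $m$ and coupling $b$.
\item $\D=\partial_t-\Delta$: the heat operator.
\item $\phi=\psi+v$: solution of the Langevin equation, with Gaussian part $\psi$.
\item $M$, $V$: renormalized exponentials of $\psi$ and of $\phi$.
\item $\VV_{g,n}$: Weil--Petersson volumes.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

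\subsection{Hyperbolic geometry}

By a \emph{group} we mean a subgroup of the fundamental group of a closed oriented hyperbolic surface, acting on $\HH$. The trivial group is denoted by $1$. If $T\ne1$ has translation length $\ell_T$, and $r_T(x)$ is the distance from $x$ to its axis, then
\begin{equation}\label{eq:displ}
\sinh\big(d(x,Tx)/2\big)=\cosh(r_T(x))\sinh(\ell_T/2).
\end{equation}

\paragraph{Kernels.}
Let $p_t$ be the kernel of $P_t=e^{t\Delta}$ on $\HH$, and let $p^\Gamma_t(x,y)=\sum_{T\in\Gamma}p_t(x,Ty)$. We have $p_t(x,x)\le\frac1{4\pi t}$. The Harnack inequality of Li and Yau \cite{LY} gives, uniformly in $y$,
\begin{equation}\label{eq:Harnack}
p_s(x',y)\le Cp_t(x,y)\qquad\text{if } s\ge1,\quad 1\le t-s\le10,\quad d(x,x')\le10.
\end{equation}
For $\kappa>0$, let $G_\kappa=\int_0^\infty e^{-\kappa t}p_t\,dt$, and let $s_\kappa>1$ solve $s(s-1)=\kappa$. As a function of the distance $d$, the kernel $G_\kappa$ is comparable to $1+\log\frac1d$ for $d\le1$ and to $e^{-s_\kappa d}$ for $d\ge1$. For a set $A$ of nontrivial elements of a group, write
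\begin{equation}\label{eq:lambda}
\lambda_A(x)=\sum_{T\in A}G_\kappa(x,Tx),\qquad\Lambda_A(x)=\int_\HH G_\kappa(x,y)\lambda_A(y)\,dy.
\end{equation}
By \eqref{eq:displ}, $\lambda_A$ changes by a bounded factor over bounded distances. Hence $\lambda_A\le C\Lambda_A$. For a closed surface $X=\Gamma\backslash\HH$, Selberg's computation of the hyperbolic terms in the trace formula reads
\begin{equation}\label{eq:Selberg}
\Psi_\kappa(X):=\int_X\lambda_{\Gamma\setminus1}=\kappa\int_X\Lambda_{\Gamma\setminus1}=\frac{d}{d\kappa}\log\zeta_X(s_\kappa)=\sum_{\alpha\in\cP(X)}\Psi_\kappa(\ell_\alpha).
\end{equation}
Here $\Psi_\kappa(\ell)=\frac2{2s_\kappa-1}\sum_{k\ge0}\frac{\ell}{e^{(s_\kappa+k)\ell}-1}$ is the same integral for the hyperbolic cylinder with core length $\ell$. It is $O(\log\frac1\ell)$ at $0$ and $O(\ell e^{-s_\kappa\ell})$ at infinity.

\paragraph{Thin parts.}
We measure the thickness at $x$ by
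\[
\iota_\Gamma(x)=\min\Big(1,\ \inf_{T\in\Gamma\setminus1}\ell_T\cosh r_T(x)\Big).
\]
The function $\log\iota_\Gamma$ is $1$-Lipschitz. By the collar lemma \cite[Chapter 4]{Bu}, the set $\{\iota_\Gamma<1\}$ projects to disjoint collars around short geodesics. In each collar $\iota_\Gamma=\ell\cosh r$, where $\ell$ is the length of the core and $r$ is the distance to it. Any unit ball contains at most $C/\iota_\Gamma(x)$ points of the orbit of $x$. In a collar with generator $T$, the distance $d(x,T^kx)$ is comparable to $k\iota_\Gamma(x)$ for $1\le k\le1/\iota_\Gamma(x)$. Summing over the orbit, we get
\begin{equation}\label{eq:thin}
\sum_{T\in\Gamma}e^{-s_\kappa d(x,Tx)}+\lambda_{\Gamma\setminus1}(x)+p_2^\Gamma(x,x)\le\frac C{\iota_\Gamma(x)},
\qquad
\int_{X\cap\{\iota_\Gamma<1\}}\frac{dx}{\iota_\Gamma(x)}\le C\Psi_\kappa(X).
\end{equation}
Likewise, $p_t^\Gamma(x,x)\le\frac1{4\pi t}+C_\delta$ for all $t>0$ if $\iota_\Gamma(x)\ge\delta/2$.

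\subsection{The Weil--Petersson measure}\label{sec:WPfacts}

Let $\VV_{g,n}(\mathbf L)$ be the volume of the moduli space of surfaces of genus $g$ with $n$ geodesic boundaries of lengths $\mathbf L$, and let $\VV_{g,n}=\VV_{g,n}(\mathbf 0)$. Write $k=2g-2+n$ and $\ww(k)=k!\,k^{-3/2}$, with $\ww(0)=1$. We use the following results.
\begin{itemize}
\item[(W1)] $\VV_{g,n}(\mathbf L)$ is a polynomial of degree at most $3k$ with nonnegative coefficients, and it is at most $\VV_{g,n}e^{\sum_iL_i/2}$ \cite{Mi07,Mi13}.
\item[(W2)] For fixed $n$, we have $\VV_{g,n}\sim C(4\pi^2)^k\ww(k)$ as $g\to+\infty$ \cite{MZ}. Moreover $\VV_{g,n+4}\le\VV_{g+1,n+2}$ \cite{Mi13}. Hence $\VV_{g,n}\le C(4\pi^2)^k\ww(k)$ for all $g$ and $n$.
\item[(W3)] The topological type of a multicurve is a stable graph $\mathsf G$, with one vertex for each complementary piece and one edge for each curve. Let $F\ge0$ be an $\mathrm{Aut}(\mathsf G)$-invariant function of the lengths. The integral over $\mathcal M_g$ of the sum of $F$ over the geodesic multicurves of type $\mathsf G$ is
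\[
\frac1{|\mathrm{Aut}\,\mathsf G|}\int F(\mathbf L)\prod_v\VV_{g_v,n_v}(\mathbf L_v)\prod_eL_e\,dL_e
\]
\cite{Mi07}. Conventions differ by a bounded factor per edge, which will not matter.
\item[(W4)] Under $\PW$, the lengths $(\ell_\alpha)$ converge to a Poisson process with intensity $\frac{\cosh\ell-1}\ell d\ell$. For fixed $L$, with probability tending to $1$, all the primitive closed geodesics of length at most $L$ are simple \cite{MP}.
\end{itemize}
It follows that for fixed $L$, the surface is $L$-separated with probability tending to $1$. Indeed, if $T_1,T_2$ violate the definition, they freely generate the group of a pair of pants or of a one-holed torus. On these two surfaces, a simple closed curve is a basis element or a commutator. So $T_1^2T_2^2$ gives a non-simple closed geodesic of length $O(L)$.

Finally, a closed surface of genus $g$ has at most $C(g-1)e^L$ primitive closed geodesics of length at most $L$ \cite[Theorem 4.1.6 and Lemma 6.6.4]{Bu}. So for $s>1$ there is $C_1$ such that
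\begin{equation}\label{eq:Buser}
\sum_{\ell_\alpha>L}e^{-s\ell_\alpha}\le C_1(2g-2)e^{-(s-1)L}\qquad\text{for all }L\ge0.
\end{equation}

\subsection{Massive Liouville measures}

Let $\sigma_\eps=2\pi\int_0^\infty e^{-s}p_{s+2\eps}(x,x)\,ds$. This renormalization constant is the same for all surfaces. Let $X$ be closed, let $m,b:X\to(0,1]$ be smooth, and set
\[
\mathcal H_\eps(\phi)=\frac1{2\pi}\int_X\Big(\frac{m-1}2(\phi^2-\sigma_\eps)-Q\phi+\frac b\gamma e^{\gamma\phi-\gamma^2\sigma_\eps/2}\Big).
\]
Let $\phi^\circ$ be the centered Gaussian field on $X$ with covariance $2\pi(1-\Delta)^{-1}$. For $\phi=P_\eps\phi^\circ$ and $\eps\to0$, the function $\phi^2-\sigma_\eps$ converges to a distribution ${:}\phi^2{:}$. The function $be^{\gamma\phi-\gamma^2\sigma_\eps/2}$ converges to a chaos measure $V$, see \cite{RV}. So $\mathcal H_\eps(P_\eps\phi^\circ)$ has a limit $\mathcal H$ in probability. The exponential of minus its polynomial part is bounded in $L^p$ if $p(1-\min m)<1$.

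We write $F_X(m,b)=\log\E[e^{-\mathcal H}]$, and we denote by $\langle\cdot\rangle_{m,b}$ the law of $\phi^\circ$ biased by $e^{-\mathcal H}$. Along smooth variations of the parameters,
\begin{equation}\label{eq:dF}
\dot F_X=-\frac1{4\pi}\Big\langle\int_X\dot m\,{:}\phi^2{:}\Big\rangle_{m,b}-\frac1{2\pi\gamma}\Big\langle\int_X\frac{\dot b}b\,V\Big\rangle_{m,b},
\qquad\lim_{t\to0}F_X(1,tb)=\frac{Q^2}{4\pi}|X|.
\end{equation}
Changing $\mu$ shifts the Liouville field by a constant and multiplies $Z(X)$ by $e^{\mathrm{const}\cdot|X|}$. We may therefore choose $\mu$ as in the next lemma, which is proved in the Appendix.

\begin{lem}\label{lem:massless}
There are $\mu>0$ and $c_0\in\R$, depending only on $\gamma$, such that for every $X$,
\[
\log Z(X)=c_0|X|-\frac12\log\zeta_X(s_1)+\lim_{m\to0}F_X(m,1),
\]
where $m$ is constant. Moreover, $\langle\cdot\rangle_{m,1}$ converges to the law of the Liouville field as $m\to0$.
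\end{lem}

\section{The Langevin equation creates a mass}\label{sec:mass}

\subsection{The equation}\label{sec:eq}

\paragraph{Parameters.}
Fix $\delta\in(0,\frac14]$ and a group $\Gamma_0$. Write $\iota=\iota_{\Gamma_0}$ and $\Omega=\{\iota\ge\delta/2\}$. Let $\chi\in[0,1]$ be a fixed smooth function of $\iota$, equal to $1$ on $\{\iota\ge\delta\}$ and to $0$ outside $\Omega$. Given $m_1,m_2\in(0,1]$, set
\[
m=m_1\chi+m_2(1-\chi),\qquad n=\chi+m_2(1-\chi).
\]
Let $b:\HH\to(0,1]$ be smooth and $\Gamma_0$-invariant. On a first reading, one may assume $\iota\ge\delta$ and $b=1$. Then $\Omega=\HH$, the mass $m$ is constant and $n=1$.

Let $\Gamma'\subset\Gamma\subset\Gamma_0$ be subgroups, let $u\in[0,1]$ and let $\eps\in(0,1)$. Let $\xi^\Gamma$ and $\xi^{\Gamma'}$ be independent white noises on $\R\times\Gamma\backslash\HH$ and $\R\times\Gamma'\backslash\HH$, with time filtration $(\mathcal F_t)$. We lift them to $\R\times\HH$ and set $\xi=\sqrt u\,\xi^\Gamma+\sqrt{1-u}\,\xi^{\Gamma'}$. With $\D=\partial_t-\Delta$, we consider on $\R\times\HH$ the equation
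\begin{equation}\label{eq:SPDE}
(\D+m)\phi=q-V+\sqrt{4\pi}\,P_\eps\xi,\qquad V=b\,e^{\gamma\phi-\gamma^2\sigma_\eps/2}.
\end{equation}
We take $q=Q$, except where the value $q=Q/2$ is indicated. Let $\psi$ be the stationary solution of $(\D+n)\psi=\sqrt{4\pi}P_\eps\xi$. Then \eqref{eq:SPDE} means that $v=\phi-\psi$ solves
\begin{equation}\label{eq:v}
(\D+m)v=q+\vartheta-Me^{\gamma v},\qquad\vartheta=(1-m_1)\chi\psi,\qquad M=b\,e^{\gamma\psi-\gamma^2\sigma_\eps/2}.
\end{equation}

\paragraph{Maximum principle and existence.}
Fix an origin $o\in\HH$. We call a continuous function on $\R\times\HH$ \emph{tempered} if it is $O(e^{\eta(|t|+d(o,x))})$ for every $\eta>0$. For $z=(t,x)$, we write $\mathbf E_z$ for the expectation over a path $(B_s)_{s\ge0}$ started from $z$, independent of the noise. Its time coordinate is $t-s$, and its space coordinate is a Brownian motion with generator $\Delta$. Let $F,H$ be tempered, and let $k$ be continuous with $\inf k>0$. If $(\D+k)F\le H$ on $\{F>0\}$, then It\^o's formula gives
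\begin{equation}\label{eq:FK}
F(z)\le\mathbf E_z\int_0^\tau e^{-\int_0^sk(B_r)dr}H(B_s)\,ds,\qquad\tau=\inf\{s:F(B_s)\le0\}.
\end{equation}

For fixed parameters, $\psi$ is smooth in space, H\"older in time, and a.s. $O(\sqrt{1+|t|+d(o,x)})$. The same growth bound holds for $\overline v=(\D+m)^{-1}(q+\vartheta)$, which is a supersolution of \eqref{eq:v}. The function $\overline v-(\D+m)^{-1}(Me^{\gamma\overline v})$ is a tempered subsolution. Exhaustion by bounded domains gives a tempered solution between the two, and it is unique by \eqref{eq:FK}. It is adapted and stationary in time, and $v$ and $V$ have moments of all orders.

We write $\E^\Gamma$ for the expectation when $u=1$. The case $u=0$ is then $\E^{\Gamma'}$. Only the noise is regularized in \eqref{eq:SPDE}. This preserves the maximum principle but not reversibility, and the next lemma, proved in the Appendix, shows that the limit is still the right one.

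\begin{lem}\label{lem:cutoff}
Assume that $\Gamma\backslash\HH$ is closed, and let $\varphi$ be a smooth real function on it. As $\eps\to0$, the $\E^\Gamma$-expectations at a fixed time of
\[
\int\varphi\phi,\qquad\int\varphi(\phi^2-\sigma_\eps),\qquad\int\varphi V,\qquad\exp\Big(i\int\varphi\phi\Big)
\]
converge to the corresponding expectations under $\langle\cdot\rangle_{m,b}$.
\end{lem}

\subsection{Gaussian estimates and a lower bound}

Until the end of Section~\ref{sec:covers}, constants depend only on $\gamma$, $\delta$ and the exponents in the statements. In particular, they are uniform in the groups and in $u,\eps,m_1,m_2$.

\begin{lem}\label{lem:escape}
For every $c>0$, there is $c'>0$ such that $\mathbf E_{(0,x)}\big[e^{-c\int_0^t\chi(B_s)ds}\big]\le\iota(x)^{-1/4}e^{-c't}$, and such that $-\Delta+c\chi\ge c'$ on $L^2(\Gamma\backslash\HH)$.
\end{lem}

\begin{proof}
In a collar, we have $\Delta\log\cosh r=1$. Let $F$ be a smooth function of $\iota$ with $0\le F\le\log\frac1\iota$, equal to $\log\frac1\iota$ for $\iota\le\frac12$ and to $0$ near $\iota=1$. Then $\nabla F$ and $\Delta F$ are bounded, and $-\Delta F=1$ on $\{\chi<1\}$. Hence $(-\Delta+c\chi)e^{\eta F}\ge\frac\eta2e^{\eta F}$ for $\eta\le\frac14$ small enough. Both claims follow from the existence of this positive supersolution.
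\end{proof}

We can write $\psi(t,x)=\int_0^\infty\big(K_s(x),(\xi^\Gamma,\xi^{\Gamma'})(t-s)\big)ds$, where $K_s(x)$ is a nonnegative element of $L^2(\Gamma\backslash\HH)\oplus L^2(\Gamma'\backslash\HH)$. It is obtained by periodizing the kernel of $\sqrt{4\pi}\,e^{s(\Delta-n)}P_\eps$. Since $\chi\le n\le1$, we have
\[
4\pi e^{-2s}p_{2s+2\eps}(x,x)\le\|K_s(x)\|^2\le4\pi p^\Gamma_{2s+2\eps}(x,x).
\]
For $s\ge1$, Lemma~\ref{lem:escape} also gives $\|K_s(x)\|^2\le Ce^{-cs}p_2^\Gamma(x,x)$. By \eqref{eq:thin}, it follows that
\begin{equation}\label{eq:var}
0\le\E[\psi(t,x)^2]-\sigma_\eps\le C/\iota_\Gamma(x).
\end{equation}
Moreover, for $x\in\Omega$,
\begin{equation}\label{eq:j}
\|K_s(x)\|\le j(s),\qquad\text{where}\quad j(s)^2=\Big(\frac1{2s}+C\Big)\one_{0<s\le1}+Ce^{-cs}\one_{s>1}.
\end{equation}
The covariances of $\psi$ are nonnegative. Between two points of $\Omega$ at time lag $\tau$, the covariance is at most
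\[
J(\tau):=\int_\R j(s)j(s+\tau)\,ds\le C\big(1+\log_+|\tau|^{-1}\big)e^{-c|\tau|}.
\]

We call the parameters \emph{admissible} if $b=1$ on $\Omega$ and $\E[M]\le C_0$ everywhere, where $C_0$ is a large constant depending only on $\gamma$ and $\delta$. By \eqref{eq:var}, this holds for $b=1$ if $\iota_\Gamma\ge\delta$. \emph{We assume admissibility from now on.} Note that $\E[M]\ge1$ on $\Omega$.

\begin{lem}\label{lem:lower}
For $q\in\{Q/2,Q\}$, we have $v\ge-\frac1\gamma\log Y-\Theta$, where
\[
Y(z)=1+\gamma\,\mathbf E_z\int_0^\infty e^{-\gamma qs/2}M(B_s)\,ds,\qquad
\Theta(z)=\mathbf E_z\Big[\sup_{t\ge0}\int_0^t\Big(-\vartheta(B_s)-\frac q2\Big)ds\Big].
\]
Moreover, $\E[Y(z)]\le C$ and $\|\Theta(z)\|_p\le C_p$ for all $p$.
\end{lem}

\begin{proof}
We have $\D\log Y\ge\D Y/Y\ge\gamma M/Y-\gamma q/2$. Let $F=-\frac1\gamma\log Y-v$. On $\{F>0\}$, we have $e^{\gamma v}\le1/Y$ and $v\le-F$, so $(\D+m)F\le-\vartheta-q/2$. The exponential weight in \eqref{eq:FK} is nonincreasing and at most $1$. An integration by parts in $s$ therefore gives $F\le\Theta$.

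The bound on $\E[Y]$ follows from $\E[M]\le C_0$. Now fix the path $B$. Since $\vartheta$ vanishes outside $\Omega$ and $J$ is integrable, the centered Gaussian process $\int_0^t\vartheta(B_s)ds$ has increments of variance at most $C|t-t'|$. Its supremum over $[0,2^i]$ thus has Gaussian tails at scale $2^{i/2}$. A union bound over $i$ and Minkowski's inequality give the bound on $\Theta$.
\end{proof}

\subsection{Killing along a path}

The next result is the core of the argument. The point is that it does not degenerate as $m\to0$ or $\eps\to0$.

\begin{prop}\label{prop:mass}
Let $\omega$ be a deterministic continuous path in $\HH$, defined on a compact interval. Let $z_s=(s,\omega_s)$ and $I=\{s:\omega_s\in\Omega\}$. Then
\[
\E\Big[\exp\Big(-\gamma\int_I\min(M,V)(z_s)\,ds\Big)\Big]\le Ce^{-c|I|}.
\]
\end{prop}

\begin{proof}
We may assume $|I|\ge1$. We denote by $\phi^-=\psi+v^-$ the solution for $q=Q/2$.

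\emph{Step 1: an event of positive probability.}
Fix $\beta\in(\gamma^2/4,1)$. Let $z=(s,x)$ with $x\in\Omega$, and let $\P_z$ be $\P$ biased by $M(z)$. For $\tau>0$, let $N_\tau=\E[M(z)\,|\,\mathcal F_{s-\tau}]$. By \eqref{eq:j}, the variance $\mathsf v(\tau)$ of $\E[\psi(z)\,|\,\mathcal F_{s-\tau}]$ is at most $\frac12\log_+\frac1\tau+C$. By Girsanov's theorem, under $\P_z$ we have
\[
N_\tau=\E[M(z)]\exp\Big(\gamma W_{\mathsf v(\tau)}+\frac{\gamma^2}2\mathsf v(\tau)\Big)
\]
for a standard Brownian motion $W$. Since $\gamma^2/2<2\beta$, there is a constant $C_2$ such that the event
\[
A_z=\{\forall\tau>0,\ N_\tau\le C_2(1+\tau^{-\beta})\}
\]
has $\P_z$-probability at least $\frac34$. If $F\ge0$ is $\mathcal F_{s-\tau}$-measurable, we keep only the constraint at time $\tau$ and condition on $\mathcal F_{s-\tau}$ to get
\begin{equation}\label{eq:trunc}
\E[M(z)\one_{A_z}F]\le C_2(1+\tau^{-\beta})\,\E[F].
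\end{equation}
As $\beta<1$, this gives $\E[M(z)\one_{A_z}Y(z)]\le C$. Under $\P_z$, the field $\psi$ is shifted by a nonnegative function, which can only decrease $\Theta(z)$. By Lemma~\ref{lem:lower} and Markov's inequality, there is $C_3$ such that $A'_z=A_z\cap\{v^-(z)\ge-C_3\}$ has $\P_z$-probability at least $\frac12$.

Consider the random measure $\nu$ and its energy $\mathcal J$, defined by
\[
\nu(ds)=\one_I(s)M(z_s)\one_{A'_{z_s}}ds,\qquad\mathcal J=\iint J(s-s')\,\nu(ds)\nu(ds').
\]
We have $\E[\nu(\R)]\ge|I|/2$. By \eqref{eq:trunc}, the measure $\E[\nu\otimes\nu]$ has density at most $C(1+|s-s'|^{-\beta})$ on $I^2$. Hence $\E[\nu(\R)^2]\le C|I|^2$ and $\E[\mathcal J]\le C|I|$. By the Paley--Zygmund and Markov inequalities, for a suitable $C_4$, the event
\[
E=\{\nu(\R)\ge|I|/4\ \text{ and }\ \mathcal J\le C_4|I|\}
\]
has probability at least $c$.

\emph{Step 2: perturbing the noise.}
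Take a noise in $E$, and add to it a pair $\mathbf h=(h,h')$ of $L^2$ functions. Let $\widehat\phi,\widehat M,\widehat V$ correspond to the new noise and to $q=Q$. The other symbols still refer to the original noise. Define
\[
H=\sqrt{4\pi}P_\eps\big(\sqrt u\,|h|+\sqrt{1-u}\,|h'|\big),\qquad k=(\D+n)^{-1}H\ge0.
\]
By \eqref{eq:j}, for $x\in\Omega$ we have
\[
k(s,x)\le\overline k(s):=\int_0^\infty j(r)\|\mathbf h(s-r)\|\,dr,\qquad\text{and}\qquad\|\overline k\|_{L^2(\R)}\le C\|\mathbf h\|.
\]
Let
\[
y(s)=\sup_{r\ge0}\int_{s-r}^s\Big(\overline k(t)-\frac Q2\Big)dt.
\]
This function of time is bounded, nonnegative and absolutely continuous, with $y'\ge\overline k-Q/2$. Since $0\le n-m\le\one_\Omega$, we obtain
\[
(\D+m)(k+y)\ge H-(n-m)k+\overline k-\frac Q2\ge H-\frac Q2.
\]
Let $F=\phi^--k-y-\widehat\phi$. On $\{F>0\}$ we have $\widehat\phi\le\phi^-$, so \eqref{eq:SPDE} and the last display give $(\D+m)F\le0$ there. By \eqref{eq:FK}, we conclude that $\widehat\phi\ge\phi^--k-y$ everywhere. We also have $\widehat M\ge Me^{-\gamma k}$. Hence
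\begin{equation}\label{eq:sprinkle}
\int_I\min(\widehat M,\widehat V)(z_s)\,ds\ge\int e^{-\gamma(C_3+\overline k+y)}d\nu.
\end{equation}

We now show that $\overline k$ and $y$ are bounded on a large part of $\nu$. By the Cauchy--Schwarz inequality,
\[
\nu(\overline k>1)\le\int\overline k\,d\nu\le\|\mathbf h\|\sqrt{\mathcal J}.
\]
On $\{y>0\}$, the maximal function of $\overline k$ exceeds $Q/2$. So this set has Lebesgue measure at most $C\|\mathbf h\|^2$, by the Hardy--Littlewood inequality. Since $y'\ge-Q/2$, if $y(s)>Q$ then $y>0$ on $[s,s+1]$. As $J\ge c$ on $[-1,1]$, we get
\[
\nu(y>Q)\le\int_{\{y>0\}}\nu([r-1,r])\,dr\le C\|\mathbf h\|\sqrt{\mathcal J}.
\]
Thus, if $\|\mathbf h\|^2\le c_1|I|$ with $c_1$ small, then $\nu(\overline k\le1,\,y\le Q)\ge|I|/8$. The right-hand side of \eqref{eq:sprinkle} is then at least $c|I|$.

\emph{Step 3: conclusion.}
Since $\P(E)\ge c$, the Gaussian isoperimetric inequality \cite{Bo} shows that, with probability at least $1-Ce^{-c|I|}$, the noise is the sum of an element of $E$ and of some $\mathbf h$ with $\|\mathbf h\|^2\le c_1|I|$. By Step 2, on this event the integral in the statement is at least $c|I|$.
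\end{proof}

\subsection{Local bounds}

Let $\cB_x=[-1,1]\times B(x,2)$. Let $\theta$ be a fixed smooth cutoff supported inside $\cB_x$ and equal to $1$ on $[-\frac12,\frac12]\times B(x,1)$. We write $\|\cdot\|_+$ for the norm of $L^2([-1,1],H^1_0(B(x,2)))$ and $\|\cdot\|_-$ for the dual norm. If $(\D+k)F=H$ with $k\ge0$, multiplying by $\theta^2F$ gives the energy inequality
\begin{equation}\label{eq:energy}
\|\theta F\|_+^2\le C\int_{\cB_x}F^2+\int\theta^2FH.
\end{equation}
A \emph{test function at $x$} is a smooth function supported in $B(x,1)$ whose $C^1$ norm is at most a fixed constant. Let $\varphi$ be one, and let $F$ be jointly stationary in time with $\psi$. Averaging over $t\in[-\frac12,\frac12]$ gives
\begin{equation}\label{eq:dual}
\Big|\int\varphi\,\E[\psi F]\Big|\le C\,\E\big[\|\psi\|_-\|\theta F\|_+\big].
\end{equation}
At equal times, the covariance of $\psi$ at $y,y'\in B(x,2)$ is at most $C\sum_{T\in\Gamma}G_1(y,Ty')+C/\iota(x)$. We integrate it against the Green function of $B(x,2)$ and use \eqref{eq:thin} to get
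\begin{equation}\label{eq:Hminus}
\E\big[\|\psi\|_-^2\big]\le C/\iota(x).
\end{equation}
Since $\psi$ is Gaussian, this also controls the higher moments of $\|\psi\|_-$.

\begin{lem}\label{lem:local}
For all $z=(t,x)$, all $p$ and every test function $\varphi$ at $x$, we have
\[
\|v(z)\|_p\le C_p\,\iota(x)^{-1/4},\qquad\Big|\int\varphi\,\E[\phi^2-\sigma_\eps]\Big|\le\frac C{\iota(x)}.
\]
If $m_2=1$, then moreover $\|v(z)\|_p\le C_p$ and $\int_{B(x,2)}\E[V]\le C$.
\end{lem}

\begin{proof}
The negative part of $v$ is controlled by Lemma~\ref{lem:lower}. For the positive part, the inequality $e^{\gamma v}\ge\gamma v$ gives $(\D+m+\gamma M)v\le Q+\vartheta$. We apply \eqref{eq:FK} and integrate by parts on each unit time interval:
\[
v(z)\le\sum_{i\ge0}\mathbf E_z\Big[e^{-\int_0^i(m+\gamma M)(B_s)ds}\Big(Q+\sup_{i\le r\le i+1}\Big|\int_i^r\vartheta(B_s)ds\Big|\Big)\Big].
\]
For a fixed path, the second factor has bounded moments. By Proposition~\ref{prop:mass}, the $L^{2p}$ norm of the first one is at most $C\exp(-c\int_0^i\chi(B_s)ds)$. Lemma~\ref{lem:escape} then gives the first bound. If $m_2=1$, then $m=1$ outside $\Omega$, so this norm is at most $Ce^{-ci}$, and $\|v(z)\|_p\le C_p$. The bound on $\E[V]$ follows from the identity $\E[V]=Q+(\Delta-m)\E[v]$.

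We now apply \eqref{eq:energy} to \eqref{eq:v}. We have $-vMe^{\gamma v}\le M/\gamma$ and $|\int\theta^2v\vartheta|\le C\|\psi\|_-\|\theta v\|_+$. Hence $\E[\|\theta v\|_+^2]\le C/\iota(x)$. To conclude, we expand $\phi^2=\psi^2+2\psi v+v^2$ and use \eqref{eq:var}, \eqref{eq:dual} and \eqref{eq:Hminus}.
\end{proof}

\section{Comparing a surface with its covers}\label{sec:covers}

\subsection{Interpolation of the noise}

In this subsection we assume $m_2=1$. This is no restriction when $\iota\ge\delta$. Let $\pp(z,z')\ge0$ be the kernel of $(\D+m+\gamma V)^{-1}$. By the Feynman--Kac formula, $\pp((t,x),(t-s,y))$ is $p_s(x,y)$ times the average of $e^{-\int(m+\gamma V)}$ over Brownian bridges. We apply Proposition~\ref{prop:mass} to each bridge, and recall that $m=1$ outside $\Omega$. This gives a constant $\kappa\in(0,1]$ such that
\begin{equation}\label{eq:kernel}
\big\|\pp\big((t,x),(t-s,y)\big)\big\|_{16}\le Ce^{-\kappa s}p_s(x,y).
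\end{equation}
From now on, we use this $\kappa$ in \eqref{eq:lambda}. We abbreviate $\lambda=\lambda_{\Gamma\setminus\Gamma'}$ and $\Lambda=\Lambda_{\Gamma\setminus\Gamma'}$, where $\Gamma\setminus\Gamma'$ is the set difference.

\begin{prop}\label{prop:compare}
Assume that $m_2=1$ and that the parameters are admissible for all $u\in[0,1]$.
\begin{enumerate}
\item If $\iota(x)\ge\delta/6$ and $\varphi$ is a test function at $x$, then $\big|\int\varphi\,(\E^\Gamma[\phi^2]-\E^{\Gamma'}[\phi^2])\big|\le C\Lambda(x)$.
\item Let $m_1=1$, and replace $b$ by $tb$ with $t\in(0,1]$. Then $0\le Q-\E[\phi]\le Ct$ and $|\E^\Gamma[\phi]-\E^{\Gamma'}[\phi]|\le Ct\Lambda$ at every point.
\item If $\iota\ge\delta$ and $\varphi$ is smooth, real and supported in a ball $B$, then $\big|\E^\Gamma[e^{i\int\varphi\phi}]-\E^{\Gamma'}[e^{i\int\varphi\phi}]\big|\le C_{\varphi,B}\int_B\Lambda$.
\end{enumerate}
\end{prop}

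\begin{proof}
\emph{Step 1: the interpolation formula.}
Let $\pp_\eps$ be obtained from $\pp$ by applying $P_\eps$ in the second variable. Differentiating \eqref{eq:SPDE} with respect to the noise gives
\[
\frac{\partial\phi(z)}{\partial\xi(z_1)}=\sqrt{4\pi}\,\pp_\eps(z,z_1),\qquad
\frac{\partial^2\phi(z)}{\partial\xi(z_1)\partial\xi(z_2)}=-4\pi\gamma^2\int\pp(z,z')V(z')\pp_\eps(z',z_1)\pp_\eps(z',z_2)\,dz'.
\]
For each functional $F$ in the statement, Gaussian integration by parts gives
\[
\partial_u\E[F]=\frac12\sum_{T\in\Gamma\setminus\Gamma'}\iint\E\Big[\frac{\partial^2F}{\partial\xi(t,y)\,\partial\xi(t,Ty)}\Big]dt\,dy.
\]
This follows from the finite-dimensional formula, by replacing $P_\eps\xi$ with its averages on finitely many small cells. Dominated convergence applies for fixed parameters: the spatial covariance of $P_\eps\xi$ is bounded, $\pp$ is at most $e^{-s\inf m}p_s$, and $\phi$ and $V$ have bounded moments. Now define
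\[
\cL(z,z')=2\pi\sum_{T\in\Gamma\setminus\Gamma'}\iint\pp_\eps\big(z,(t,y)\big)\pp_\eps\big(z',(t,Ty)\big)dt\,dy,
\]
as well as $\cL(z)=\cL(z,z)$ and $\cU(z)=\gamma^2\int\pp(z,z')V(z')\cL(z')\,dz'$. Then
\begin{equation}\label{eq:interp}
\partial_u\E[\phi]=-\E[\cU],\qquad\partial_u\E[\phi^2]=2\,\E[\cL-\phi\,\cU].
\end{equation}

\emph{Step 2: a bound on $\cL$.}
Let $\cL^*$ and $\cU^*$ be the suprema of $\cL$ and $\cU$ over $\cB_x$. Let $z=(t',x')\in\cB_x$. We bound $\pp$ by the heat kernel to see that the times $t\ge-2$ contribute to $\cL(z)$ at most
\[
2\pi\sum_{T\in\Gamma\setminus\Gamma'}\int_0^3p_{2s+2\eps}(x',Tx')\,ds\le C\lambda(x).
\]
For earlier times, the Markov property and \eqref{eq:Harnack} give
\begin{equation}\label{eq:box}
\sup_{z\in\cB_x}\pp\big(z,(-2-s,y)\big)\le C\int p_4(x,y')\,\pp\big((-2,y'),(-2-s,y)\big)dy'.
\end{equation}
By \eqref{eq:kernel}, the right-hand side has $L^{16}$ norm at most $Ce^{-\kappa s}p_{4+s}(x,y)$. The Minkowski and H\"older inequalities yield
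\begin{equation}\label{eq:Lstar}
\|\cL^*\|_8\le C\lambda(x)+C\sum_{T\in\Gamma\setminus\Gamma'}\int_0^\infty e^{-2\kappa s}p_{8+2s+2\eps}(x,Tx)\,ds\le C\lambda(x).
\end{equation}

\emph{Step 3: a bound on $\cU$.}
Start the path $B$ from $z$ and kill it at rate $m+\gamma V$. The measure $\gamma\pp(z,z')V(z')dz'$ is at most the law of the point where it dies. For an integer $i\ge-1$ and $y\in\HH$, consider the box $[-i-1,-i]\times B(y,1)$. Let $\pi(i,y)$ be the supremum over $z\in\cB_x$ of the probability that the path visits this box before dying. Let $\cL^*(i,y)$ be the supremum of $\cL$ on the box. Then
\[
\cU^*\le C\sum_{i\ge-1}\int\pi(i,y)\,\cL^*(i,y)\,dy.
\]
By the strong Markov property, a Brownian motion started from $y'$ hits $B(y,1)$ before time $3$ with probability at most $Cp_4(y',y)$. We combine this with \eqref{eq:box} for $i\ge2$, and with \eqref{eq:Harnack} for $i\le1$. In both cases $\|\pi(i,y)\|_8\le Ce^{-\kappa i}p_{i+6}(x,y)$. By \eqref{eq:Harnack}, the sum of these bounds over $i$ is at most $CG_\kappa(x,y)$. With \eqref{eq:Lstar} and stationarity, we obtain
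\begin{equation}\label{eq:Ustar}
\|\cU^*\|_4\le C\Lambda(x).
\end{equation}

\emph{Step 4: conclusion.}
We have $(\D+m+\gamma V)\cU=\gamma^2V\cL$, so \eqref{eq:energy} gives
\[
\|\theta\cU\|_+\le C(\cU^*+\cL^*)\Big(1+\int_{\cB_x}V\Big)^{1/2}.
\]
We insert this in \eqref{eq:dual} and use H\"older's inequality with exponents $4,4,2$. If $\iota(x)\ge\delta/6$, then \eqref{eq:Hminus}, \eqref{eq:Lstar}, \eqref{eq:Ustar} and Lemma~\ref{lem:local} give $|\int\varphi\,\E[\psi\,\cU]|\le C\Lambda(x)$. The terms $\E[v\,\cU]$ and $\E[\cL]$ satisfy the same bound. By \eqref{eq:interp}, the first item follows.

In the second item, we have $m=1$ and $\vartheta=0$. So $v\le Q$ and $\E[V]\le Ct$, which bounds $Q-\E[\phi]=G_1\E[V]$. Moreover $\pp\le e^{-s}p_s$, so $\cL\le C\lambda$ deterministically, and $\E[\cU]\le Ct\Lambda$.

In the third item, the derivative in $u$ is bounded by $\int|\varphi|\,\E[\cU]+\iint|\varphi(y)\varphi(y')|\,\E[\cL((0,y),(0,y'))]$. By \eqref{eq:kernel}, the last expectation is at most $C\sum_{T\in\Gamma\setminus\Gamma'}G_\kappa(y,Ty')$. Its integral over $y'\in B$ is at most $C_B\lambda(y)$ for $y\in B$.
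\end{proof}

\subsection{Thick surfaces}\label{sec:thick}

\begin{proof}[Proof of Theorem~\ref{thm:det}, item 1]
We may assume $\delta\le\frac14$. Let $\varphi_x\ge0$ be a radial test function at $x$ with integral $1$, with the same profile for all $x$. Let $\Gamma$ be a group with $\iota_\Gamma\ge\delta$, and take $\Gamma_0=\Gamma$. We indicate the constant values of $m$ and $b$ as subscripts, and define the local free energy
\[
\ff^\Gamma_\eps(x)=\frac1{4\pi}\int_0^1dm\int\varphi_x\,\E^\Gamma_{m,1}[\phi^2-\sigma_\eps]-\frac1{2\pi\gamma}\int_0^1\frac{dt}t\int\varphi_x\,\big(Q-\E^\Gamma_{1,t}[\phi]\big).
\]
By Lemma~\ref{lem:local} and Proposition~\ref{prop:compare}, both integrands are bounded, and for $\Gamma'\subset\Gamma$ we have
\begin{equation}\label{eq:fcomp}
|\ff_\eps^\Gamma-\ff_\eps^{\Gamma'}|\le C\Lambda_{\Gamma\setminus\Gamma'}.
\end{equation}
If $X=\Gamma\backslash\HH$ is closed, then $\ff^\Gamma_\eps$ has a pointwise limit $\ff^\Gamma$ as $\eps\to0$, by Lemma~\ref{lem:cutoff}. When $m=1$, we have $\int_X\E[V]=\int_X(Q-\E[\phi])$. So integrating \eqref{eq:dF} gives
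\begin{equation}\label{eq:Fint}
\lim_{m\to0}F_X(m,1)=\frac{Q^2}{4\pi}|X|+\int_X\ff^\Gamma.
\end{equation}

We claim that the limit $\ff^H$ also exists when $H$ is trivial or cyclic. Such an $H$ is trivial or maximal cyclic in some closed surface group $\Gamma$. By residual finiteness, $\Gamma$ has decreasing normal subgroups $N_i$ of finite index with trivial intersection. A maximal cyclic subgroup is its own centralizer, so $\bigcap_iHN_i=H$. By \eqref{eq:fcomp}, used with a $\delta$ adapted to this $\Gamma$, we have $\ff_\eps^{HN_i}(x)\to\ff_\eps^H(x)$ uniformly in $\eps$. This proves the claim. The function $\ff^1$ is constant by invariance under isometries.

Let $H_\ell$ be generated by a translation of length $\ell$. We set
\[
f=c_0+\frac{Q^2}{4\pi}+\ff^1,\qquad
w(\ell)=-\sum_{k\ge0}\log\big(1-e^{-(s_1+k)\ell}\big)+\int_{H_\ell\backslash\HH}(\ff^{H_\ell}-\ff^1).
\]
These do not depend on $\delta$. The function $w$ is measurable, because $\ff_\eps^{H_\ell}(x)$ is measurable in $(\ell,x)$. Fix $s\in(1,s_\kappa)$. For $\ell\ge\delta$, the last integral is $O(\Psi_\kappa(\ell))$ by \eqref{eq:fcomp}, so $|w(\ell)|\le Ce^{-s\ell}$.

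Now let $X=\Gamma\backslash\HH$ have systole at least $\delta$, and let $H$ range over the maximal cyclic subgroups of $\Gamma$. Their conjugacy classes correspond to $\cP(X)$, and the sets $H\setminus1$ partition $\Gamma\setminus1$. By Lemma~\ref{lem:massless}, \eqref{eq:Fint} and unfolding,
\[
\log Z(X)-f|X|-\sum_\alpha w(\ell_\alpha)=\int_X\Big(\ff^\Gamma-\ff^1-\sum_H(\ff^H-\ff^1)\Big).
\]
For any choice of $H_0$, the absolute value of the integrand is at most
\[
|\ff^\Gamma-\ff^{H_0}|+\sum_{H\ne H_0}|\ff^H-\ff^1|\le C\sum_{H\ne H_0}\Lambda_{H\setminus1}.
\]
Assume that $X$ is $L$-separated. For each $x$, at most one $H$ has length at most $L$ and axis within distance $L$ of $x$. We take it as $H_0$ when it exists. After unfolding again, the error is at most $C\sum_\alpha\mathsf r_L(\ell_\alpha)$. Here $\mathsf r_L(\ell)$ is the integral of $\Lambda_{H_\ell\setminus1}$ over the whole cylinder if $\ell>L$, and over its part $\{r>L\}$ otherwise.

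We always have $\mathsf r_L(\ell)\le\Psi_\kappa(\ell)/\kappa$, which is $o(e^{-s\ell})$ as $\ell\to+\infty$. For $\ell$ in a compact set, \eqref{eq:displ} gives $\lambda_{H_\ell\setminus1}\le Ce^{-2r}$, so $\mathsf r_L(\ell)\to0$ uniformly as $L\to+\infty$. We can therefore take $\eta(L)=C\sup_{\ell\ge\delta}e^{s\ell}\mathsf r_L(\ell)$.
\end{proof}

\subsection{Surfaces with short geodesics}

\begin{proof}[Proof of Theorem~\ref{thm:det}, item 2]
Let $X=\Gamma_0\backslash\HH$ and $\delta=\frac14$. Let $\widetilde\chi\in[0,1]$ be a smooth function of $\iota$, equal to $0$ on $\Omega$ and to $1$ on $\{\iota\le\delta/4\}$. Set $b=\exp(-C_5\widetilde\chi/\iota)$. By \eqref{eq:var}, if $C_5$ is large, then $b$ is admissible for all subgroups of $\Gamma_0$ and all $u,m_1,m_2$.

By residual finiteness, $X$ has a cover $X'=\Gamma'\backslash\HH$ of finite degree $N$ with systole at least $1$. For the noise $\xi^{\Gamma'}$, the coupling $b^t$ is admissible for every $t\in[0,1]$, again by \eqref{eq:var}. We write $F(m_1,m_2,b)$ for the free energies. On $X'$, we use the lifts of the functions $\chi$ and $b$ of $X$. Let $\Psi=\Psi_\kappa(X)$. We claim that for every constant $m\in(0,1]$,
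\begin{align}
F_X(m,m,1)\le F_X(m,m,b)&\le F_X(m,1,b)+C\Psi\label{eq:c1}\\
&\le\tfrac1NF_{X'}(m,1,b)+C\Psi\label{eq:c2}\\
&\le\tfrac1NF_{X'}(m,1,1)+C\Psi\label{eq:c3}\\
&\le\tfrac1NF_{X'}(m,m,1)+C\Psi.\label{eq:c4}
\end{align}
The very first inequality holds because $b\le1$. For each of the others, we integrate \eqref{eq:dF} along a path of parameters, use Lemma~\ref{lem:cutoff}, and localize with the identity $\int\varphi_x\,dx=1$.
\begin{itemize}
\item For \eqref{eq:c1} and \eqref{eq:c4}, we vary $m_2$. The test function $(1-\chi)\varphi_x$ vanishes unless $\iota(x)<1$. By Lemma~\ref{lem:local}, the derivative of $F_X$ or of $\frac1NF_{X'}$ is bounded by $C\int_{X\cap\{\iota<1\}}1/\iota$. This is at most $C\Psi$ by \eqref{eq:thin}.
\item For \eqref{eq:c3}, we follow the path $b^t$. We have $|\log b|\le C\one_{\iota<\delta}/\iota$. As $m_2=1$, the integral of $\E[V]$ over a unit ball is bounded, so we get the same estimate.
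\item For \eqref{eq:c2}, note that $F_X-\frac1NF_{X'}$ at $(1,1,tb)$ tends to $0$ as $t\to0$. We increase $t$ to $1$, using item 2 of Proposition~\ref{prop:compare} with $\Gamma=\Gamma_0$. We then decrease $m_1$ from $1$ to $m$, using item 1 with the test functions $\chi\varphi_x$, which vanish unless $\iota(x)\ge\delta/6$. The total change is at most $\frac CN\int_{X'}\Lambda_{\Gamma_0\setminus1}\le C\Psi$.
\end{itemize}
Finally, we apply \eqref{eq:fcomp} and \eqref{eq:Fint} to the thick surface $X'$. As $\Psi_\kappa(X')\le N\Psi$, they give
\[
\lim_{m\to0}\tfrac1NF_{X'}(m,m,1)\le\Big(\frac{Q^2}{4\pi}+\ff^1\Big)|X|+C\Psi.
\]
By Lemma~\ref{lem:massless}, we obtain $\log Z(X)\le f|X|-\frac12\log\zeta_X(s_1)+C\Psi$. Since $s_2=2$, we have $\log\zeta_X(2)-\log\zeta_X(s_1)=\int_1^2\Psi_t(X)dt\le\Psi$. By \eqref{eq:Selberg}, the result follows with $s=s_\kappa$.
\end{proof}

\section{Exponential moments for Weil--Petersson surfaces}\label{sec:WP}

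This section proves Theorem~\ref{thm:WP}. We may assume $s\le2$. We write $N=2g-2$, and constants may depend on $s$ and $K$.

\subsection{Counting filling families}

Let $\Sigma$ be a compact hyperbolic surface with nonempty geodesic boundary. A finite set of primitive closed geodesics in its interior \emph{fills} $\Sigma$ if the complement of their union consists of discs and of annuli around the boundary components.

\begin{lem}\label{lem:fill}
Let $1<s'<s$ and $K\ge1$. There is $C$ such that, if $\Sigma$ has Euler characteristic $-k$, then
\[
\sum_{\cC\text{ fills }\Sigma}\ \prod_{\alpha\in\cC}Ke^{-s\ell_\alpha}\le C^ke^{-s'\ell(\partial\Sigma)/2}.
\]
\end{lem}

\begin{proof}
Fix a small $a_0>0$, and consider the geodesic arcs of length $a\le a_0$ that are orthogonal to $\partial\Sigma$ at both ends. They double to short closed geodesics in the double of $\Sigma$. By the collar lemma, there are at most $3k$ of them, and their collars cut out disjoint rectangles in $\Sigma$, which we call \emph{strips}. A strip has two sides on $\partial\Sigma$ of length $l(a)=2\operatorname{arcsinh}(1/\sinh a)$, and two ends of length $a\coth a\in[1,2]$. Let $l_{\mathrm{tot}}$ be the sum of $l(a)$ over the strips.

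We first show that
\begin{equation}\label{eq:strips}
\ell(\partial\Sigma)/2\le l_{\mathrm{tot}}+2\pi k/a_0.
\end{equation}
In the universal cover, take two boundary lines at distance $a$. Consider a point of the first line at distance $t$ from the common perpendicular. Its distance $d$ to the second line satisfies $\sinh d=\sinh a\cosh t$. If $d\le a_0$, then $a\le a_0$ and $t\le l(a)/2$, so the point is on a side of a strip. At all other points of $\partial\Sigma$, the inward normal segments of length $a_0/2$ are disjoint. Since $\Sigma$ has area $2\pi k$, this proves \eqref{eq:strips}.

A closed geodesic $\alpha$ that meets the central arc of a strip crosses the strip from end to end. Let $\ell^*_\alpha$ be the sum of $l(a)$ over all its crossings. We claim that, if $a_0$ is small enough,
\begin{equation}\label{eq:coding}
\sum_\alpha e^{-s\ell_\alpha+s'\ell_\alpha^*}\le Ck.
\end{equation}
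The geodesics with no crossing contribute at most $Ck$, by \eqref{eq:Buser} applied to the double. Suppose that $\alpha$ has $i\ge1$ crossings. A lift of $\alpha$ crosses successive oriented lifted strips $\mathsf R_0,\dots,\mathsf R_i$, where $\mathsf R_i=T\mathsf R_0$ and $T$ represents $\alpha$. This sequence determines $\alpha$, and we can take $\mathsf R_0$ in a fixed set of at most $6k$ representatives. Let $d_j$ be the distance between the midpoints of the exit end of $\mathsf R_{j-1}$ and of the entry end of $\mathsf R_j$. Then
\[
\ell_\alpha\ge\ell_\alpha^*+\sum_{j=1}^i(d_j-2),\qquad\ell_\alpha^*\ge i\,l(a_0).
\]
The subrectangles of length $1$ at the ends of the lifted strips are disjoint, and their areas are bounded below. So a unit ball contains a bounded number of midpoints. As $s>1$, the sum of $e^{-s(d_j-2)}$ over the choices of $\mathsf R_j$ is at most a constant $C_6$ independent of $a_0$. The geodesics with crossings thus contribute at most $6k\sum_{i\ge1}(C_6e^{-(s-s')l(a_0)})^i$. This proves \eqref{eq:coding}.

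A filling set meets every central arc, so it satisfies $\sum_{\alpha\in\cC}\ell_\alpha^*\ge l_{\mathrm{tot}}$. The sum in the lemma is therefore at most
\[
e^{-s'l_{\mathrm{tot}}}\prod_\alpha\big(1+Ke^{-s\ell_\alpha+s'\ell_\alpha^*}\big),
\]
and we conclude by \eqref{eq:strips} and \eqref{eq:coding}.
\end{proof}

\subsection{Summing over topological types}

Let $\cC\subset\cP(X)$ be finite. Each connected component of the union of $\cC$ is either a simple closed geodesic, or fills a subsurface with geodesic boundary, possibly $X$ itself. These subsurfaces have disjoint interiors, which the simple components avoid. Let $-k(\cC)$ be their total Euler characteristic. Each complementary disc or annulus in them has area at most the length of the part of its boundary that lies on $\cC$. Hence
\begin{equation}\label{eq:isop}
\pi k(\cC)\le\sum_{\alpha\in\cC}\ell_\alpha.
\end{equation}

\begin{lem}\label{lem:types}
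For every $K\ge1$, there are $\eta\in(0,1)$ and $C_K$ such that, for all $g$,
\[
\EW\Big[\sum_{\cC:\,k(\cC)<\eta N}\ \prod_{\alpha\in\cC}Ke^{-s\ell_\alpha}\Big]\le C_K.
\]
\end{lem}

\begin{proof}
The simple components of $\cC$ and the boundaries of the filled subsurfaces form a multicurve. In its stable graph $\mathsf G$, we mark the vertices that correspond to filled subsurfaces. The set $\cC$ is determined by this marked multicurve, a filling set in each marked piece, and the list of the curves of the multicurve that belong to $\cC$. This list contains every curve with no marked side. Write $k_v=2g_v-2+n_v$, so that $\sum_vk_v=N$ and $n_v\le k_v+2$.

Fix $s'\in(1,s)$ and let $\beta=(s'-1)/2$. We use (W3), together with Lemma~\ref{lem:fill} at the marked vertices. At these vertices, (W1) gives
\[
\VV_{g_v,n_v}(\mathbf L)\le\beta^{-3k_v}\VV_{g_v,n_v}(\beta\mathbf L)\le\beta^{-3k_v}\VV_{g_v,n_v}e^{\beta\sum_iL_i/2}.
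\]
So an edge of length $L$ receives a factor $e^{-(1+\beta)L/2}$ from each marked side, and $e^{L/2}$ from each unmarked side. It receives a further factor $Ke^{-sL}$ if it has no marked side, and at most $1+K$ otherwise. In all cases, its integral against $L\,dL$ is finite.

Call a vertex \emph{small} if $k_v<\eta N$, and \emph{large} otherwise. Marked vertices are small. By (W2), after summing over the markings, the expectation is at most
\begin{equation}\label{eq:graphs}
\sum_{\mathsf G}\frac1{|\mathrm{Aut}\,\mathsf G|}\,\frac{\prod_v\ww(k_v)}{\ww(N)}\prod_{v\text{ large}}C^{1+n_v}\prod_{v\text{ small}}C^{k_v},
\end{equation}
where $C$ does not depend on $\eta$.

Suppose that there are $r\le N$ small vertices with $n$ half-edges in total, and $r'\le1/\eta$ large ones with $n'$ half-edges in total. We label the vertices and the half-edges. The sum over $\mathsf G$ with weight $1/|\mathrm{Aut}\,\mathsf G|$ is then at most a sum over $r$, $r'$ and the sequences $(k_v,n_v)$, with weight
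\[
\frac{(n+n'-1)!!}{r!\prod_vn_v!}\le\frac{\sqrt{2^{n+n'}n!\,n'!}}{r!\prod_vn_v!}\le\prod_{v\text{ large}}\frac{(2r')^{n_v/2}}{\sqrt{n_v!}}\prod_{v\text{ small}}\frac{e\,2^{n_v/2}\,r^{n_v/2-1}}{\sqrt{n_v!}}.
\]
Here we used $r!\ge(r/e)^r$ and the multinomial bound $n!\le r^n\prod_{v\text{ small}}n_v!$, as well as its analogue for $n'$. Let $j=\sum_{v\text{ small}}k_v$. We have $\ww(N-j)/\ww(N)\le(e/N)^j(1+j)^{3/2}$, so
\[
\frac{\prod_v\ww(k_v)}{\ww(N)}\le\frac{\prod_{v\text{ large}}\ww(k_v)}{\ww(N-j)}\prod_{v\text{ small}}k_v!\Big(\frac CN\Big)^{k_v}.
\]
Since $\sum_{i}\ww(i)\ww(k-i)\le C\ww(k)$ and $r'\le1/\eta$, the sum over the data of the large vertices is at most a constant $C_\eta$, uniformly in $j$.

For a small vertex, we have $r^{n_v/2-1}/\sqrt{n_v!}\le\sqrt{N^{k_v}/k_v!}$. Indeed, $n_v-2\le k_v$, and $i\mapsto N^i/i!$ is nondecreasing on $\{0,\dots,N\}$. So the sum over the data of one small vertex is at most
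\[
\sum_{1\le k<\eta N}C^k\sqrt{k!/N^k}\le\sum_{k\ge1}(C\sqrt\eta)^k,
\]
which is at most $\frac12$ if $\eta$ is small. Summing over $r$ bounds \eqref{eq:graphs} by $2C_\eta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:WP}}

It is enough to show that for every $K\ge1$, we have $\PW(S_s\ge x)\le CK^{-x/4}$, uniformly in $g$ and in $x\ge4$. By \eqref{eq:Buser}, we may assume $x\le C_1N$. Define $L$ by $C_1Ne^{-(s-1)L}=x/2$. On the event $\{S_s\ge x\}$, we have
\begin{equation}\label{eq:short}
\sum_{\ell_\alpha\le L}e^{-s\ell_\alpha}\ge x/2.
\end{equation}
Let $\eta$ be given by Lemma~\ref{lem:types}. Since $L\le C\log(CN/x)$, there is $\eta'>0$ such that $xL<\eta N$ whenever $x\le\eta'N$.

\paragraph{Case 1: $x\le\eta'N$.}
Let $i=\lfloor x/4\rfloor$. Every term of \eqref{eq:short} is at most $1$. So the sum of $\prod_{\alpha\in\cC}e^{-s\ell_\alpha}$ over the sets $\cC$ of $i$ geodesics of length at most $L$ is at least $i^i/i!\ge1$. By \eqref{eq:isop}, these sets satisfy $k(\cC)<\eta N$. Lemma~\ref{lem:types} and Markov's inequality give $\PW(S_s\ge x)\le C_KK^{-i}$.

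\paragraph{Case 2: $x>\eta'N$.}
Now $L$ is at most a constant $L_0$. By \eqref{eq:short}, there are at least $x/2$ primitive closed geodesics of length at most $L_0$. Each of them meets a bounded number of the others. Indeed, at a point $y$ where two of them meet, the thickness is bounded below, as otherwise both would lie in the same collar. So only a bounded number of deck transformations move a lift of $y$ by at most $3L_0$.

We can therefore select $cx$ of these geodesics that are pairwise disjoint. Each contains a non-contractible simple loop. No four of these loops are freely homotopic. Otherwise, two of the geodesics would lie in the annulus bounded by the two extreme loops, and would be equal. Hence $X$ has a set $\cC$ of at least $cx/3$ disjoint simple closed geodesics of length at most $L_0$, and $k(\cC)=0$.

We apply Lemma~\ref{lem:types} with another constant $K'>e^{sL_0}$ and get $\PW(S_s\ge x)\le C_{K'}(K'e^{-sL_0})^{-cx/3}$. Taking $K'$ large concludes the proof.\qed

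\section{Contiguity and its consequences}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\widetilde R_g=\zeta_X(2)Z(X)e^{-f|X|}$, so that $R_g=\widetilde R_g/\EW[\widetilde R_g]$. By item 2 of Theorem~\ref{thm:det} and \eqref{eq:Selberg},
\[
\log\widetilde R_g\le\frac14\log\zeta_X(2)+\sum_\alpha\Big(\frac12\sum_{k\ge2}\log(1-e^{-k\ell_\alpha})+C\Psi_\kappa(\ell_\alpha)\Big).
\]
The summand is at most $-c/\ell_\alpha+C\log(1/\ell_\alpha)$ for small lengths, and at most $C\ell_\alpha e^{-s_\kappa\ell_\alpha}$ for large ones. So for $s\in(1,s_\kappa)$, we have
\begin{equation}\label{eq:dom}
\widetilde R_g\le\zeta_X(2)^{1/4}e^{CS_s}\le e^{CS_s}.
\end{equation}
By Theorem~\ref{thm:WP}, the variables $\widetilde R_g$ are bounded in $L^p(\PW)$ for every $p$.

Set $\rho(\ell)=e^{w(\ell)}\prod_{k\ge2}(1-e^{-k\ell})^2$. Under $\PW$, the inverse of the systole is tight by (W4), and $S_s$ is tight for every $s>1$. For each $L$, the surface is $L$-separated with probability tending to $1$. So item 1 of Theorem~\ref{thm:det} gives
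\begin{equation}\label{eq:approx}
\log\widetilde R_g-\sum_\alpha\log\rho(\ell_\alpha)\xrightarrow[g\to+\infty]{}0\qquad\text{in $\PW$-probability.}
\end{equation}

Let $\Pi$ be the Poisson process of (W4). We claim that $\sum_\alpha\log\rho(\ell_\alpha)$ converges in distribution to $\sum_{\ell\in\Pi}\log\rho(\ell)$, jointly with the length spectrum. Lengths smaller than $\delta$ are absent with probability close to $1$. Lengths larger than $L$ contribute at most $Ce^{-cL}S_{s'}$ for some $s'>1$. On $[\delta,L]$, the function $\log\rho$ is bounded, and we approximate it in $L^1(d\ell)$ by continuous functions. This is legitimate for two reasons. First, non-simple geodesics are absent with high probability. Second, by (W1)--(W3), the intensity of the lengths of simple closed geodesics has a bounded density on $[0,L]$, uniformly in $g$. The claim follows from (W4).

Thus $\widetilde R_g$ converges in distribution to $\prod_{\ell\in\Pi}\rho(\ell)$, which is a.s. positive and finite. By uniform integrability,
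\begin{equation}\label{eq:a}
\EW[\widetilde R_g]\xrightarrow[g\to+\infty]{}a:=\E\Big[\prod_{\ell\in\Pi}\rho(\ell)\Big]\in(0,+\infty).
\end{equation}
Both items now follow from \eqref{eq:dom}, \eqref{eq:approx} and \eqref{eq:a}. Under $\PW$, the densities $R_g$ are uniformly integrable and their inverses are tight. This gives the two directions of contiguity.
\end{proof}

We can also check that $\rho$ is not almost everywhere $1$. There is $C'$ such that, for every $\delta>0$, with positive probability $\Pi$ has a point in $(0,\delta)$ and $\sum_{\ell\in\Pi}e^{-s\ell}<C'$. For $\delta$ small, \eqref{eq:dom} forces $\prod_{\ell\in\Pi}\rho(\ell)\le\frac12$ on this event.

\begin{proof}[Proof of Corollaries~\ref{cor:geom} and~\ref{cor:mass}]
Hide, Macera and Thomas \cite[Theorem 1.1]{HMT} proved that $\PW(\lambda_1\ge\frac14-g^{-c})\to1$ for some $c>0$, and contiguity transfers this to $\P_g$. By the joint convergence above and uniform integrability, the length spectrum under $\P_g$ converges to $\Pi$ biased by $\prod_{\ell\in\Pi}\rho(\ell)$. This is the Poisson process whose intensity is multiplied by $\rho$. Finally, we have $\mathcal Z_g=e^{4\pi f(g-1)}\,\VV_{g,0}\,\EW[\widetilde R_g]$, so Corollary~\ref{cor:mass} follows from \eqref{eq:a} and (W2).
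\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
For a real $\varphi\in C_c^\infty(\HH)$, let $\Phi(\varphi)$ be the limit of $\E^1_{m,1}[e^{i\int\varphi\phi}]$ as $\eps\to0$ and then $m\to0$, along fixed ultrafilters. The functional $\Phi$ is positive definite and invariant under isometries. It is continuous at $0$, by \eqref{eq:Hminus} and Lemma~\ref{lem:local}.

Let $X$ have systole at least $\delta$. We use item 3 of Proposition~\ref{prop:compare} with $\Gamma'=1$, and pass to the limit with Lemmas~\ref{lem:cutoff} and~\ref{lem:massless}. We then average over the tangent vector. This shows that, given $X$, the characteristic functional of the lifted field at $\varphi$ differs from $\Phi(\varphi)$ by at most
\[
C_{\varphi,\delta}\,\frac{\Psi_\kappa(X)}{|X|}\le C'_{\varphi,\delta}\,\frac{S_s(X)}{|X|}
\]
for some $s>1$. By contiguity, $S_s$ and the inverse of the systole are tight under $\P_g$. So the characteristic functionals converge to $\Phi$. We conclude by L\'evy's continuity theorem for random distributions \cite{Fe}.
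\end{proof}

\appendix

\section{Appendix: proofs of technical lemmas}

Here the closed surface $X$ is fixed. Constants may depend on it, unless stated otherwise.

\subsection{Removing the mass}

\begin{proof}[Proof of Lemma~\ref{lem:massless}]
Biasing $\phi^\circ$ by $\exp(\frac{1-m}{4\pi}\int{:}\phi^2{:})$ gives the Gaussian field with covariance $2\pi(m-\Delta)^{-1}$. The logarithmic derivative in $m$ of the normalizing constant is
\[
-\frac12\Psi_m(X)-\frac{|X|}2(G_m-G_1)(x,x).
\]
The quantity $(G_m-G_1)(x,x)$ does not depend on $X$, and is bounded for $m\in(0,1]$. By \eqref{eq:Selberg}, the normalizing constant is $(\zeta_X(s_1)/\zeta_X(s_m))^{1/2}e^{-c_0|X|+o(1)}$ as $m\to0$, with $c_0$ universal. Moreover $\zeta_X(s_m)\sim m\zeta_X'(1)$.

The biased field is the sum of two independent parts. The first is a constant $c$, with density $\frac{\sqrt{m|X|}}{2\pi}e^{-m|X|c^2/4\pi}$. The second has average zero, and its density with respect to the law of $h$ tends to $1$ in every $L^p$. The regularizations by the heat kernel and by circle averages give the same chaos up to a factor that depends only on $\gamma$. So the interaction term is $\mu e^{\gamma c}M_h(X)$ for some $\mu=\mu(\gamma)$. The integral over $c$ is dominated by a multiple of $M_h(X)^{-Q|X|/(2\pi\gamma)}$, which has all moments \cite{RV}. The two powers of $m$ cancel, and dominated convergence gives \eqref{eq:Z}. The same argument applies when a bounded functional of the field is inserted.
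\end{proof}

\subsection{Removing the cutoff}

\begin{proof}[Proof of Lemma~\ref{lem:cutoff}]
The functions $m$ and $b$ are fixed and bounded below. Let $\widetilde\phi$ have the law of $P_\eps\phi^\circ$ biased by $e^{-\mathcal H_\eps}$. Write $W(\phi)=(m-1)\phi-Q+V(\phi)$, where $V(\phi)=be^{\gamma\phi-\gamma^2\sigma_\eps/2}$. The action of $\phi^\circ$ under this bias is uniformly convex, and the interaction is smooth. So the biased law is invariant for the associated Langevin equation, which is a gradient system with monotone drift (see \cite{DZ}). Applying $P_\eps$, we find that the law of $\widetilde\phi$ is invariant for
\[
(\D+1)\widetilde\phi=-P_{2\eps}W(\widetilde\phi)+\sqrt{4\pi}P_\eps\xi.
\]
We start this equation in equilibrium at time $0$, with the same noise as \eqref{eq:SPDE}. The difference $F=\phi-\widetilde\phi$ solves
\[
(\D+m)F=-\big(V(\phi)-V(\widetilde\phi)\big)-(1-P_{2\eps})W(\widetilde\phi).
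\]
We multiply by $F$ and use that $V$ is increasing. For $\eta\in(0,1)$, this gives
\[
\frac d{dt}\|F\|_{L^2}^2+c\|F\|_{H^1}^2\le C\|(1-P_{2\eps})W(\widetilde\phi)\|^2_{H^{-1}}\le C\eps^\eta\|W(\widetilde\phi)\|^2_{H^{\eta-1}}.
\]

We claim that $\E[\|W(\widetilde\phi)\|^2_{H^{\eta-1}}]$ is bounded in $\eps$ if $\eta$ is small. View $V$ as a measure. The bias is at most $\mathsf D_\eps e^{-cV(X)}$, where $\mathsf D_\eps$ is bounded in some $L^p$ with $p>1$. This takes care of the affine part of $W$. For $j\ge0$, cover $X$ with bounded overlap by balls $B$ of radius $2^{-j}$, and let $E_j=\sum_BV(B)^2$. Then
\[
\|V\|^2_{H^{\eta-1}}\le C\iint d(x,y)^{-2\eta}\,V(dx)V(dy)\le C\sum_{j\ge0}4^{j\eta}E_j.
\]
Fix $1<\beta<\min(2,4/\gamma^2)$. Under the Gaussian law, the standard moment bound for multiplicative chaos \cite{RV} gives, uniformly in $\eps$,
\[
\E\Big[\sum_BV(B)^\beta\Big]\le C2^{-j(\beta-1)(2-\beta\gamma^2/2)}.
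\]
Let $p'$ be the exponent conjugate to $p$. We have $E_j^{p'}\le CV(X)^{2p'-\beta}\sum_BV(B)^\beta$, and the factor $e^{-cp'V(X)}$ absorbs the power of $V(X)$. By H\"older's inequality, the biased expectation of $E_j$ is at most $C2^{-cj}$. This proves the claim.

We now average the differential inequality over a long time interval. At some time, we obtain a coupling of the two stationary laws such that $\E[\|\phi-\widetilde\phi\|_{H^1}^2]\le C\eps^\eta$. For $\widetilde\phi$, the four expectations in the lemma converge to the right limits by uniform integrability. This transfers directly to $\phi$ for the first and last ones. For the second one, we write $\phi^2-\widetilde\phi^2=2\widetilde\phi F+F^2$ and use that $\E[\|\widetilde\phi\|^2_{H^{-1}}]$ is bounded. For the third one, we use the stationarity relations $\E[W(\phi)]=(\Delta-1)\E[\phi]$ and $P_{2\eps}\E[W(\widetilde\phi)]=(\Delta-1)\E[\widetilde\phi]$.
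\end{proof}

\end{document}
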